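\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\def\bbR{\mathbb{R}}
\def\bbC{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\one{\mathbf{1}}

\begin{document}

\title{\bf\Large Nonlinear Panel Models with Unrestricted Feedback:\\ Exponential Order Studies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines how long a panel has to be for standard inference in a nonlinear fixed effects model whose covariates may react to past outcomes in an unknown way. The first contribution is an estimating function whose bias is exponentially small in the number $T$ of periods. It is obtained by re-centering each fixed effect along a sequentially estimated least favorable direction. It applies to analytic likelihoods with vector-valued effects, and needs no model for the feedback, no stationarity and no mixing. With $n$ units, the resulting estimator is $\sqrt{nT}$-consistent and asymptotically normal once $T\geq C\log n$, whereas earlier bias corrections that allow feedback need $T$ to be a power of $n$. For stationary covariates it attains the efficient variance when $T/\log n\to\infty$. The second contribution is a matching lower bound. In logit and probit models, the identified set lies between two balls whose radii both decay exponentially in $T$. Hence order $\log n$ periods are necessary as well as sufficient.
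\end{abstract}

\section{Introduction}

A panel model with fixed effects describes $n$ independent units, each followed for $T$ periods, through a common parameter $\theta\in\Theta\subset\bbR^p$ and unit-specific nuisance parameters $\alpha_i\in\bbR^k$. It states that
\begin{equation}\label{eq:model}
Y_{it}\mid(\alpha_i,X_{i1},Y_{i1},\ldots,X_{i,t-1},Y_{i,t-1},X_{it})\ \sim\ f(\cdot\mid X_{it},\theta_0,\alpha_i)
\end{equation}
for a known family of densities $f$. For example, $Y_{it}$ may record whether a woman is employed, $X_{it}$ whether she has a young child, and $f$ may be a logit or probit model. Model \eqref{eq:model} is silent on how $X_{it}$ depends on $\alpha_i$ and on earlier outcomes. This dependence is called \emph{feedback}, and the covariates are called predetermined. Much of the theory of nonlinear panels excludes feedback by assuming that the covariates are strictly exogenous. In the logit model, two periods then suffice for root-$n$ estimation \citep{Cha80}.

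With feedback, exact moment conditions are known in linear models \citep{AH81,AB95}, in multiplicative models \citep{Woo97}, and in some further cases such as mixed proportional hazards \citep{BDG25}. Other approaches restrict the effects \citep{AC03} or need a special regressor \citep{HL02}. The lack of a general method has long been recognized; see \citet{AHo01} and \citet{Cha22}, first circulated in 1993. \citet{BDG23} showed that the obstacle is real: with a binary covariate, point identification fails for every $T$ in most binary choice models, including the logit. Their numerical examples nevertheless gave small identified sets. To our knowledge, two basic questions have stayed open. How fast does the identified set shrink as $T$ grows? And how many periods are needed for standard inference from $n$ units?

This paper answers both questions. We construct a function $\phi(\theta)$ of the data of one unit such that
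\begin{equation}\label{eq:intro}
|E\phi(\theta_0)|\leq e^{-cT},
\end{equation}
while the derivative of $E\phi$ at $\theta_0$ is nonsingular and of order $T$. The likelihood is assumed analytic, and the observed covariates must keep varying over time. Nothing else is asked of the feedback, which may differ between units and between periods. It follows that the identified set has diameter at most $Ce^{-cT}$, and that $T\geq C\log n$ periods give a $\sqrt{nT}$-consistent, asymptotically normal estimator. For logit and probit models we also prove that the identified set contains a ball of radius $e^{-CT}$. Thus no method can work with fewer than order $\log n$ periods.

Earlier results fall into three groups. First, large-$T$ bias corrections \citep{HN04} extend to predetermined covariates under stationarity or mixing. They may be analytical \citep{HK11} or based on the jackknife \citep{DJ15}, and related corrections use priors \citep{Lan02,ABo09,Yan26}. These methods remove a fixed number of terms from an expansion in $1/T$, so they need $T$ to be at least a power of $n$. Second, corrections of high or infinite order have been developed by \citet{DW23}, \citet{BJW24} and \citet{BDPW26}. They use the likelihood of the whole outcome path given the whole covariate path, which is unknown under unrestricted feedback. Third, \citet{CFHN13} give bounds on average effects that allow feedback and can shrink exponentially. Their bounds use the first visit of the covariate to a given value, and so require discrete covariates.

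Our starting point is an idea of \citet{YCD15} in semiparametric Bayesian inference. They remove the bias caused by a nuisance prior by shifting its center by $\theta^\top\widehat h$, where $\widehat h$ estimates the least favorable direction. We apply such a shift to each fixed effect, with two changes. The direction used in period $t$ is computed from the past only, which makes the re-centered score a martingale under every feedback. The direction is also allowed to be a \emph{function} of the effect, and it is updated so that the re-centered score becomes constant in the effect up to an exponentially small error. The lower bound uses a $\theta$-dependent prior as well, this time chosen so that the integrated likelihood does not depend on $\theta$ at all.

Section~\ref{sec:pre} fixes notation and explains the re-centering. Section~\ref{sec:main} contains the construction, the bound \eqref{eq:intro} and its consequences for inference. Section~\ref{sec:ex} treats examples and states the lower bound. Proofs are collected in the Appendix.

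\section{Preliminaries}\label{sec:pre}

\subsection{Feedback and the Identified Set}

We drop the index $i$ when discussing a single unit. Write $\beta=(\theta,\alpha)$ for a generic parameter, and $\beta_0=(\theta_0,\alpha)$ for the true parameter of the unit. Except in Section~\ref{sec:binary}, both lie in $\cB=\Theta\times\cA$, where $\Theta$ and $\cA$ are compact convex sets with nonempty interior. The effect $\alpha$ may be random or fixed. Put
\[
\cO_t=\sigma(X_1,Y_1,\ldots,X_t,Y_t),\qquad \cF_t=\cO_t\vee\sigma(\alpha),\qquad \cG_t=\cF_{t-1}\vee\sigma(X_t).
\]
A \emph{structure} with parameter $\theta_0$ is any joint law of $(\alpha,X_1,Y_1,\ldots,X_T,Y_T)$ under which $Y_t$, given $\cG_t$, has density $f(\cdot\mid X_t,\beta_0)$ with respect to a measure $\mu$. The covariate $X_t$ may contain lagged outcomes. The \emph{identified set} $\Theta_T$ consists of all $\theta\in\Theta$ for which some structure with parameter $\theta$ produces the true law of the observed path.

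Let $s=(s^\theta,s^\alpha)$ be the gradient of $\log f$ in $\beta$, and write $s_t(\beta)=s(Y_t,X_t,\beta)$. The information matrix and the total variation distance at covariate value $x$ are
\[
I(x,\beta)=\int ss^\top f(y\mid x,\beta)\,d\mu(y),\qquad
d_x(\beta,\beta')=\frac12\int|f(y\mid x,\beta)-f(y\mid x,\beta')|\,d\mu(y).
\]
Superscripts denote blocks of a matrix, a dot denotes a derivative in $\theta$, and $|\cdot|$ is the Euclidean norm. We write $A\succeq c$ if all eigenvalues of the symmetric matrix $A$ are at least $c$.

\subsection{Least Favorable Directions and Dependent Priors}\label{sec:lfd}

Suppose for a moment that the time average of $I(X_t,\beta_0)$ has a limit $\bar I$. The least favorable direction of the unit and the efficient information per observation are
\begin{equation}\label{eq:lfd}
h^\ast=-(\bar I^{\alpha\alpha})^{-1}\bar I^{\alpha\theta},\qquad
\widetilde I=E\big[\bar I^{\theta\theta}+\bar I^{\theta\alpha}h^\ast\big].
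\end{equation}
The matrix $\widetilde I^{-1}$ is the asymptotic variance of the bias-corrected fixed effects maximum likelihood estimator in long panels \citep{HN04,HK11}.

Under the dependent prior of \citet{YCD15}, the nuisance parameter is $W+\theta^\top\widehat h$, with $W$ drawn from a prior $\Pi$. Consider the following sequential version around a trial value $\theta$. When the common parameter is $\vartheta$, the effect in period $t$ is $W+H_{t-1}(W)(\vartheta-\theta)$, where the matrix-valued function $H_{t-1}$ is $\cO_{t-1}$-measurable. For finitely supported $\Pi$, say, the score of the integrated likelihood at $\vartheta=\theta$ is the posterior mean of
\begin{equation}\label{eq:Gamma}
\Gamma(w)=\sum_t\big\{s^\theta_t(\theta,w)+H_{t-1}(w)^\top s^\alpha_t(\theta,w)\big\}.
\end{equation}
At $(\theta,w)=\beta_0$, this is a martingale whatever the feedback. If $\Gamma$ were constant in $w$, the integrated score would therefore be unbiased for every $\Pi$. The choice $H_{t-1}=h^\ast$ makes only the first derivative of $\Gamma$ small. We shall choose $H_{t-1}$ so that all derivatives become exponentially small together.

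\section{Main Results}\label{sec:main}

\subsection{An Estimating Function with Exponentially Small Bias}

We need two assumptions. The first concerns the outcome model alone.

\begin{assumption}[Analytic likelihood]\label{as:1}
There are $r_0,K>0$ such that every $\log f(y\mid x,\cdot)$ extends holomorphically to $\cB^+=\{\beta\in\bbC^{p+k}:\operatorname{dist}(\beta,\cB)<r_0\}$. On $\cB^+$ we have $|s(y,x,\cdot)|\leq M(y,x)$ for a measurable $M\geq1$. For all $x$ and all $\beta\in\cB$,
\[
\int M^4f\,d\mu\leq K,\qquad \int sf\,d\mu=0,\qquad \int(\partial s/\partial\beta^\top)f\,d\mu=-I(x,\beta).
\]
\end{assumption}

The second says that the covariates keep varying. Some condition of this kind is needed, since a covariate that is constant in time cannot be separated from the effect.

\begin{assumption}[Excitation]\label{as:2}
There are an integer $L$ and $\lambda>0$ such that, for $0\leq t\leq T-L$ and all $\beta,\beta'\in\cB$,
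\[
E\Big[\sum_{j=t+1}^{t+L}d_{X_j}(\beta,\beta')\,\Big|\,\cO_t\Big]\geq\lambda|\beta-\beta'|\quad\text{almost surely}.
\]
\end{assumption}

Assumption~\ref{as:2} involves only the law of the observed path. It therefore places no restriction on the competing structures in the definition of $\Theta_T$. In index models it reduces to a condition on second moments; see Section~\ref{sec:ex}. Unless stated otherwise, constants depend only on $(p,k,\cB,r_0,K,L,\lambda)$.

The construction has one tuning parameter, a small number $r>0$. Set
\[
\gamma=r^7,\qquad m=\lceil rT\rceil .
\]
The first $m$ periods give a rough pilot estimate, for which we use the minimum distance method of \citet{Yat85}. Let $\mathcal N\subset\cB$ be a minimal $r^2$-net of $\cB$. For $b,b'\in\mathcal N$, let $A_{bb'}(x)=\{y:f(y\mid x,b)>f(y\mid x,b')\}$ and
\[
Z_{bb'}(\beta)=\frac1m\sum_{t=1}^m\Big[\one\{Y_t\in A_{bb'}(X_t)\}-\int_{A_{bb'}(X_t)}f(y\mid X_t,\beta)\,d\mu(y)\Big].
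\]
The pilot $\widetilde\beta=(\widetilde\theta,a)$ minimizes $\max_{b,b'}|Z_{bb'}(\beta)|$ over $\beta\in\mathcal N$.

The remaining periods are used to build the re-centered score. For a function $g$ that is holomorphic near $0\in\bbC^k$, let $Dg=(D_1g,\ldots,D_kg)$ be the vector of divided differences
\[
D_lg(u)=\{g(u)-g(u_1,\ldots,u_{l-1},0,u_{l+1},\ldots,u_k)\}/u_l .
\]
Given $\theta$ and $v\in\bbR^p$, put $v_t=v\one\{t\leq T-m\}$. Start from $G_m\equiv0$ and define, for $m<t\leq T$,
\begin{equation}\label{eq:rec}
\begin{aligned}
h_{t-1}(u)&=\gamma\,DG_{t-1}(u),\\
G_t(u)&=G_{t-1}(u)+v_t^\top s_t^\theta(\theta,a+u)+h_{t-1}(u)^\top s^\alpha_t(\theta,a+u).
\end{aligned}
\end{equation}
The number $G_T(0)$ is linear in $v$. Our estimating function $\phi(\theta)\in\bbR^p$ is defined by
\[
v^\top\phi(\theta)=G_T(0).
\]

Thus $G_t$ is a running version of \eqref{eq:Gamma}. The direction $h_{t-1}$ responds to whatever dependence on the effect has built up so far. In the last $m$ periods no new $\theta$-score is added, and the remaining dependence dies out. Only the Taylor coefficients of $G_t$ up to degree $T-t$ affect $G_T(0)$. For fixed $k$, one can therefore compute $\phi(\theta)$ exactly from the Taylor coefficients of the scores in a number of arithmetic operations polynomial in $T$.

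\begin{example}[Linear model]
Let $Y_t=\theta_0X_t+\alpha+N(0,1)$ and $v=1$. Then $h_t$ does not depend on $u$, and $-h_t$ is an exponentially weighted average of the past values of $v_tX_t$. We get $\phi(\theta)=\sum_t(v_tX_t+h_{t-1})(Y_t-\theta X_t-a)$, with predictable weights whose sum is exponentially small. This special case is close to the forward deviations of \citet{AB95} and to the recursive decorrelation of \citet{DMST18}.
\end{example}

\begin{theorem}\label{thm:bias}
Under Assumptions~\ref{as:1} and~\ref{as:2}, there are constants $r_1,C_1,c>0$ with the following property. If $r\leq r_1$ and $r^8T\geq C_1\log(2T)$, then
\[
|E\phi(\theta_0)|\leq\exp(-cr^8T),
\]
and $-v^\top E\dot\phi(\theta)\,v\geq cT|v|^2$ for all $v\in\bbR^p$ and all $\theta\in\Theta$ with $|\theta-\theta_0|\leq r^{3/2}$.
\end{theorem}

No rank condition on $\phi$ is assumed; it is part of the conclusion. Taking $r=r_1$ gives a bound on the identified set.

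\begin{corollary}\label{cor:set}
Under Assumptions~\ref{as:1} and~\ref{as:2}, $\sup_{\theta\in\Theta_T}|\theta-\theta_0|\leq Ce^{-cT}$.
\end{corollary}

\subsection{Inference with Logarithmically Many Periods}

Now consider $n$ independent units that share a fixed $\theta_0$ in the interior of $\Theta$. They satisfy Assumption~\ref{as:2} with the same $(L,\lambda)$. Their structures are otherwise arbitrary and may change with $i$, $n$ and $T$. Put
\[
\Phi_n(\theta)=\frac1{nT}\sum_{i=1}^n\phi_i(\theta),\qquad \bar\theta=\frac1n\sum_{i=1}^n\widetilde\theta_i .
\]
Let $\widehat\theta$ be a zero of $\Phi_n$ in $\Theta$ nearest to $\bar\theta$, with $\widehat\theta=\bar\theta$ if there is none. Let $\widehat J=-\dot\Phi_n(\widehat\theta)$ and $\widehat\Sigma=(nT)^{-1}\sum_i\phi_i(\widehat\theta)\phi_i(\widehat\theta)^\top$.

\begin{theorem}\label{thm:clt}
Let Assumptions~\ref{as:1} and~\ref{as:2} hold. There are constants $r_1,C_1>0$, where $r_1$ may also depend on the distance from $\theta_0$ to the boundary of $\Theta$, such that if $n\to\infty$ and
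\begin{equation}\label{eq:tune}
r\leq r_1,\qquad r^8T\geq C_1\log(nT),
\end{equation}
then $\widehat\theta-\theta_0=O_P((nT)^{-1/2})$ and
\[
\sqrt{nT}\,\widehat\Sigma^{-1/2}\widehat J\,(\widehat\theta-\theta_0)\rightsquigarrow N_p(0,\mathrm{Id}).
\]
\end{theorem}

With $r=r_1$, condition \eqref{eq:tune} holds as soon as $T\geq C\log n$. Since the sequence of structures is arbitrary, the resulting Wald confidence sets are asymptotically valid uniformly over the feedback.

Protection against feedback costs nothing to first order when the covariates happen to be stable over time. In that case $h_t$ recovers the least favorable direction.

\begin{assumption}[Stable averages]\label{as:3}
The units are i.i.d.\ copies of the first $T$ periods of one infinite process, and there is a random matrix $\bar I$ such that
\[
\lim_{N\to\infty}\ \sup_{t\geq0}\ E\Big|\frac1N\sum_{j=t+1}^{t+N}I(X_j,\beta_0)-\bar I\Big|=0 .
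\]
\end{assumption}

By the ergodic theorem, the displayed condition holds whenever $(\alpha,X_t)_{t\geq1}$ is stationary.

\begin{theorem}\label{thm:eff}
In the setting of Theorem~\ref{thm:clt}, suppose also that Assumption~\ref{as:3} holds and $r\to0$. Then $\sqrt{nT}(\widehat\theta-\theta_0)\rightsquigarrow N_p(0,\widetilde I^{-1})$, with $\widetilde I$ as in \eqref{eq:lfd}.
\end{theorem}

A sequence $r\to0$ satisfying \eqref{eq:tune} exists whenever $T/\log n\to\infty$.

The same recursion handles average effects. Let $\psi$ be holomorphic on $\cB^+$, real on $\cB$, and scaled so that $|\psi|\leq1$. For example, $\psi$ may be proportional to the difference between the choice probabilities at two covariate values. Run \eqref{eq:rec} with $v=0$, starting from $G_m(u)=\psi(\theta,a+u)$, and set $\chi(\theta)=G_T(0)$.

\begin{corollary}\label{cor:ape}
In the setting of Theorem~\ref{thm:clt},
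\[
\frac1n\sum_{i=1}^n\chi_i(\widehat\theta)-\frac1n\sum_{i=1}^n\psi(\theta_0,\alpha_i)=O_P\big(\sqrt{\gamma/n}\big).
\]
\end{corollary}

If $r\to0$, the estimator is thus equivalent, to order $n^{-1/2}$, to the average that uses the true effects.

\section{Examples}\label{sec:ex}

\subsection{Logit and Probit Models}\label{sec:binary}

Let $Y_t\in\{0,1\}$ and
\begin{equation}\label{eq:binary}
P(Y_t=1\mid\cG_t)=F(\theta_0^\top X_t+\alpha).
\end{equation}
Here $X_t$ lies in a compact set $\mathcal X\subset\bbR^p$, and $F$ is a real-analytic distribution function on $\bbR$ with $F'>0$. In this model the effects need not be bounded. We allow $\alpha$ to have \emph{any} distribution on $\bbR$, both in the true structure and in the definition of $\Theta_T$. For fixed constants $L$ and $\lambda_0,A,\pi_0>0$, we assume:

\medskip
(B1) $E\big[\sum_{j=t+1}^{t+L}(X_j^\top,1)^\top(X_j^\top,1)\mid\cO_t\big]\succeq\lambda_0$ for $0\leq t\leq T-L$.

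(B2) $P(|\alpha|\leq A)\geq\pi_0$.
\medskip

\noindent Let $B=\sup_{\Theta\times\mathcal X}|\theta^\top x|$ and $q=\frac12\min\{F(-A-B),1-F(A+B)\}$. Choose $A'\geq A$ so that $F(B-A')$ and $1-F(A'-B)$ are at most $q/2$. We compute the pilot with $\cA=[-A',A']$, and retain a unit only on the event
\[
\Lambda=\Big\{q\leq\frac1m\sum_{t=1}^mY_t\leq1-q\Big\}.
\]

\begin{theorem}\label{thm:upper}
In model \eqref{eq:binary}, assume (B1) and (B2). Then $\sup_{\theta\in\Theta_T}|\theta-\theta_0|\leq Ce^{-cT}$, and Theorem~\ref{thm:clt} holds for the sample of retained units. The constants depend on $(F,\Theta,\mathcal X,L,\lambda_0,A,A',\pi_0)$.
\end{theorem}

The exponential order cannot be improved. This is so at every structure of the following kind, even one in which the covariates are in fact randomized.

\medskip
(B3) The law $\pi$ of $\alpha$ has bounded, infinite support. Given $\cF_{t-1}$, the covariate $X_t$ has a density $g_t$ with values in $[\underline g,1/\underline g]$, for some $\underline g>0$, with respect to a probability $\nu$ on $\mathcal X$ whose covariance matrix is nonsingular.
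\medskip

\begin{theorem}\label{thm:lower}
In model \eqref{eq:binary}, assume (B3), and let $\theta_0\neq0$ be interior to $\Theta$. There is a constant $C$, not depending on $T$ or on the densities $g_t$, such that
\[
\{\theta:|\theta-\theta_0|\leq e^{-CT}\}\subset\Theta_T\qquad\text{for every }T\geq1 .
\]
The competing structures can be chosen with the same law $\pi$ of the effect.
\end{theorem}

This quantifies the failure of identification found by \citet{BDG23}, and extends it from one binary covariate to general ones. Condition (B3) implies (B1) and (B2). These two conditions are inherited by the competing structures, which have the same observed law and the same $\pi$. No sample can distinguish two structures with the same observed law, so we obtain the following.

\begin{corollary}\label{cor:nec}
In the setting of Theorem~\ref{thm:lower}, for any $n$, $T$ and any estimator $\check\theta$, there is a structure satisfying (B1) and (B2), with constants free of $(n,T)$ and with parameter $\theta$, under which $n$ i.i.d.\ units give $P(|\check\theta-\theta|\geq e^{-CT}/2)\geq1/2$.
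\end{corollary}

For $T\leq(\log n)/(4C)$ this error is at least $n^{-1/4}/2$, and for $T=o(\log n)$ no polynomial rate in $n$ is attainable. Together with Theorem~\ref{thm:upper}, this shows that order $\log n$ periods are necessary and sufficient for uniform $\sqrt{nT}$-consistency in logit and probit models with feedback.

\subsection{Models with Heterogeneous Slopes}

Let the bounded covariate $X_t\in\bbR^{p+k}$ enter through the index $\beta_0^\top X_t$, so that $k$ of its coefficients are specific to the unit. Let $Y_t$ be binary as above, Poisson with log link, or normal with unit variance. Assumption~\ref{as:1} holds with $M(y,x)=C(1+|y|)$. In each case
\[
d_x(\beta,\beta')\geq c|(\beta-\beta')^\top x|\geq c'|(\beta-\beta')^\top x|^2/|\beta-\beta'| .
\]
Hence Assumption~\ref{as:2} holds if $E[\sum_{j=t+1}^{t+L}X_jX_j^\top\mid\cO_t]\succeq\lambda_0$. \citet{Cha22} showed that the mean of a random coefficient on a predetermined covariate can fail to be identified even in a linear model. In the three models above, Corollary~\ref{cor:ape} estimates the average coefficient at rate $\sqrt n$ from $C\log n$ periods.

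\begin{remark}
The constants in the exponents of Theorems~\ref{thm:upper} and~\ref{thm:lower} do not match. We also do not claim that $T/\log n\to\infty$ is necessary for the efficient variance. The powers of $r$ in the construction were chosen to keep the proofs short, and we have not studied how to tune the method in small samples.
\end{remark}

\newpage
\centerline{\Large\bf APPENDIX}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{A.\arabic{subsection}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\theLemma}{A.\arabic{Lemma}}

\subsection{Conventions and Preliminary Lemmas}

The constants $c,C$ may change from line to line. We assume $r\leq r_1$ and $r^8T\geq C_1\log(2T)$, and we decrease $r_1$ and increase $C_1$ finitely many times. The symbol $\epsilon_T$ stands for $\exp(-cr^8T)$, again with a changing $c$. Since $1/r\leq T$, constants and fixed powers of $T$ or $1/r$ can be absorbed into $\epsilon_T$. For the same reason $\epsilon_T$ may be assumed smaller than any fixed negative power of $2T$. We write $M_t=M(Y_t,X_t)$, so that $E[M_t^4\mid\cG_t]\leq K$.

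\begin{Lemma}\label{le:info}
Uniformly in $x$, the function $I(x,\cdot)$ is bounded and Lipschitz on $\cB$, and $d_x(\beta,\beta')\leq C|\beta-\beta'|$. With $\lambda_1=4\lambda^2/L$, every $\cO_t$-measurable $\beta\in\cB$ satisfies
\begin{equation}\label{eq:exc}
E\Big[\sum_{j=t+1}^{t+L}I(X_j,\beta)\,\Big|\,\cO_t\Big]\succeq\lambda_1 .
\end{equation}
\end{Lemma}

\begin{proof}
By Cauchy's estimate, the derivative of $s$ is bounded by $CM$ on $\cB$. Hence the derivative of $ss^\top f$ is bounded by $CM^3f$, and integration along segments gives the claim on $I$. For $\Delta=\beta'-\beta$, integrating the derivative $sf$ of $f$ along the segment and using Cauchy--Schwarz gives
\[
2d_x(\beta,\beta')\leq\{\Delta^\top I(x,\beta)\Delta+C|\Delta|^3\}^{1/2}.
\]
This proves the bound on $d_x$. With Assumption~\ref{as:2} and Cauchy--Schwarz, it also yields
\[
4\lambda^2|\Delta|^2\leq L\,E\Big[\sum_{j}\Delta^\top I(X_j,\beta)\Delta\,\Big|\,\cO_t\Big]+C|\Delta|^3 .
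\]
Letting $\Delta\to0$ gives \eqref{eq:exc} for each fixed interior $\beta$. By the Lipschitz property it holds for all $\beta\in\cB$ simultaneously, and hence for $\cO_t$-measurable $\beta$.
\end{proof}

\begin{Lemma}\label{le:pilot}
For some constant $C_0$, the event $\Omega=\{|\widetilde\beta-\beta_0|\leq C_0r^2\}\in\cF_m$ satisfies $P(\Omega^c)\leq\exp(-cr^5T)$.
\end{Lemma}

\begin{proof}
The net has at most $Cr^{-2(p+k)}$ points. The summands of $Z_{bb'}(\beta_0)$ are bounded martingale differences. Apply Azuma's inequality to them, and also to the conditionally centered sums of $d_{X_t}(b,b')$ over consecutive blocks of length $L$. Outside an event of probability $Cr^{-4(p+k)}\exp(-cmr^4)$, we get for all $b,b'\in\mathcal N$
\[
|Z_{bb'}(\beta_0)|\leq r^2,\qquad \frac1m\sum_{t=1}^md_{X_t}(b,b')\geq\frac{\lambda}{2L}|b-b'|-r^2 .
\]
Let $b_0\in\mathcal N$ be nearest to $\beta_0$. Lemma~\ref{le:info} gives $\max_{b,b'}|Z_{bb'}(b_0)|\leq Cr^2$, so the same bound holds at $\widetilde\beta$. By the definition of the sets $A_{bb'}$,
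\[
\frac1m\sum_{t=1}^md_{X_t}(\widetilde\beta,b_0)=Z_{\widetilde\beta b_0}(b_0)-Z_{\widetilde\beta b_0}(\widetilde\beta)\leq Cr^2 .
\]
Hence $|\widetilde\beta-b_0|\leq Cr^2$, and the claim follows since $m\geq rT$.
\end{proof}

\subsection{Stability of the Recursion}\label{sec:stab}

We treat \eqref{eq:rec} as a least mean squares algorithm in a Hardy space. The passage from one-step to block inequalities under conditional excitation is familiar from the finite-dimensional theory of such algorithms \citep{Guo94}.

For $g(u)=\sum_{\mathbf j}g_{\mathbf j}u^{\mathbf j}$, holomorphic near the polydisc $\{\max_l|u_l|\leq r\}$, define
\[
\|g\|^2=\sum_{\mathbf j}|g_{\mathbf j}|^2r^{2(j_1+\cdots+j_k)} .
\]
This is the mean of $|g|^2$ over the torus $\{|u_l|=r\text{ for all }l\}$. Let $\langle\cdot,\cdot\rangle$ be the corresponding inner product; for vector-valued functions we sum over coordinates. Put $g^\circ=g-g(0)$. Comparing coefficients gives
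\begin{equation}\label{eq:hardy}
\langle g^\circ,u_lg'\rangle=r^2\langle D_lg,g'\rangle,\qquad \|g^\circ\|^2\leq r^2\|Dg\|^2\leq k\|g^\circ\|^2
\end{equation}
for any two such functions $g,g'$. Cauchy--Schwarz on the coefficients gives
\begin{equation}\label{eq:eval}
|g(u)-g(0)|\leq2(|u|/r)\,\|g^\circ\|\qquad\text{if }|u|\leq r/2 .
\end{equation}

In this subsection $\theta\in\bbC^p$ is nonrandom and $|\theta-\theta_0|\leq\kappa r$, where $\kappa\leq1$ is a small constant fixed in Lemma~\ref{le:stab}. We cover both uses of \eqref{eq:rec}: either $|v|=1$ and $G_m=0$, or $v=0$ and $G_m=\psi(\theta,a+\cdot)$. In the second case $\|G_m^\circ\|\leq Cr$, so $\|h_m\|\leq C\gamma$. By induction, $G_t$ and $h_t=\gamma DG_t$ are $\cO_t$-measurable and jointly holomorphic in $(\theta,u)$. Define
\[
\zeta_t=(v_t,h_{t-1}),\qquad \Delta_t=G_t-G_{t-1}=\zeta_t^\top s_t(\theta,a+\cdot),\qquad I_t=I(X_t,\theta_0,a),
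\]
and the energy $\cE_t=\gamma^2r^{-2}\|G_t^\circ\|^2$. By \eqref{eq:hardy},
\[
\cE_t\leq\|h_t\|^2\leq k\cE_t,\qquad |\cE_j^{1/2}-\cE_t^{1/2}|\leq\|h_j-h_t\| .
\]
Expanding the square gives
\begin{equation}\label{eq:expand}
\cE_t-\cE_{t-1}=2\gamma^2r^{-2}\operatorname{Re}\langle G^\circ_{t-1},\Delta_t\rangle+\gamma^2r^{-2}\|\Delta_t^\circ\|^2 .
\end{equation}
Since $\|\Delta_t\|\leq M_t\|\zeta_t\|$, $\|G_{t-1}^\circ\|\leq r\gamma^{-1}\|\zeta_t\|$ and $\gamma/r=r^6$, we have
\begin{equation}\label{eq:step}
\|h_t-h_{t-1}\|\leq Cr^6M_t\|\zeta_t\|,\qquad |\cE_t-\cE_{t-1}|\leq3r^6M_t^2\|\zeta_t\|^2 .
\end{equation}

The first bound in \eqref{eq:step} has two consequences. As $|v_t|$ is nonincreasing,
\begin{equation}\label{eq:slow}
E\big[\|h_j-h_t\|^4\mid\cF_t\big]\leq Cr^{24}\|\zeta_{t+1}\|^4\qquad\text{for }t\leq j\leq t+L .
\end{equation}
Also $1+\|h_t\|\leq(1+Cr^6M_t)(1+\|h_{t-1}\|)$, so $E[(1+\|h_t\|)^4\mid\cF_m]\leq C\exp(Cr^6T)$. For small $r$, this growth is slower than the decay in Lemma~\ref{le:pilot}. Therefore
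\begin{equation}\label{eq:bad}
E\big[(1+\|h_t\|)^4\one_{\Omega^c}\big]\leq\epsilon_T\qquad\text{for }m\leq t\leq T .
\end{equation}

\begin{Lemma}[Energy inequality]\label{le:energy}
With $\tau=r+|\theta-\theta_0|/r$,
\[
E[\cE_t-\cE_{t-1}\mid\cG_t]\leq-2\gamma\operatorname{Re}\langle(0,h_{t-1}),I_t\zeta_t\rangle+C(\gamma\tau+\one_{\Omega^c})\|\zeta_t\|^2 .
\]
\end{Lemma}

\begin{proof}
On $\Omega^c$ this follows from \eqref{eq:step}, so we work on $\Omega$. The function $\beta\mapsto E[s_t(\beta)\mid\cG_t]$ is holomorphic and bounded on $\cB^+$. It vanishes at $\beta_0$, where its derivative is $-I(X_t,\beta_0)=-I_t+O(r^2)$. Taylor's formula gives, uniformly on the polydisc,
\[
E[s_t(\theta,a+u)\mid\cG_t]=-I_t\,(0,u)+O(r\tau).
\]
As $\zeta_t$ is $\cG_t$-measurable,
\begin{equation}\label{eq:drift}
E[\Delta_t\mid\cG_t]=-\sum_{l=1}^ku_l\,(I_t\zeta_t)_{p+l}+R_t,\qquad \|R_t\|\leq Cr\tau\|\zeta_t\| .
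\end{equation}
By \eqref{eq:hardy}, the inner product of $G_{t-1}^\circ$ with the sum in \eqref{eq:drift} equals $r^2\gamma^{-1}\langle(0,h_{t-1}),I_t\zeta_t\rangle$. Inserted in \eqref{eq:expand}, this gives the main term. The term $R_t$ contributes at most $2\gamma^2r^{-2}\|G_{t-1}^\circ\|\|R_t\|\leq C\gamma\tau\|\zeta_t\|^2$. The last term of \eqref{eq:expand} contributes at most $C\gamma r^5\|\zeta_t\|^2$.
\end{proof}

\begin{Lemma}[Stability]\label{le:stab}
If $\kappa$ and $r_1$ are small enough, then for $m\leq j<t\leq T$,
\[
E\|h_t\|^4\leq Ce^{-c\gamma(t-j)}E\|h_j\|^4+C|v_{j+1}|^4+\epsilon_T .
\]
In particular, $E\|\zeta_t\|^4\leq C$ for all $t$, and $E\|h_T\|^4\leq\epsilon_T$.
\end{Lemma}

\begin{proof}
Write $\cE_t^2-\cE_{t-1}^2=2\cE_{t-1}(\cE_t-\cE_{t-1})+(\cE_t-\cE_{t-1})^2$. By \eqref{eq:step}, the last term has expectation at most $C\gamma r^5E\|\zeta_t\|^4$. Lemma~\ref{le:energy} and \eqref{eq:bad} then give
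\begin{align*}
E\cE_t^2-E\cE_{t-1}^2\leq{}&-4\gamma E\big[\cE_{t-1}\langle h_{t-1},I_t^{\alpha\alpha}h_{t-1}\rangle\big]\\
&+C\gamma|v_t|\,E\|\zeta_t\|^3+C\gamma\tau E\|\zeta_t\|^4+\epsilon_T .
\end{align*}
Sum this over the periods $t+1,\ldots,t+L$. In the first term, replace the energy and the direction by their values $\cE_t$ and $h_t$ at the start of the block. By \eqref{eq:slow} and H\"older's inequality, this costs at most $C\gamma r^6E\|\zeta_{t+1}\|^4$. Now $\cE_t$, $h_t$ and $a$ are $\cO_t$-measurable, so \eqref{eq:exc} applies to each Taylor coefficient of $h_t$. We obtain
\[
E\cE_{t+L}^2\leq(1-4\lambda_1\gamma)E\cE_t^2+C\gamma|v_{t+1}|\,E\|\zeta_{t+1}\|^3+C\gamma\tau E\|\zeta_{t+1}\|^4+\epsilon_T .
\]
Here $\|\zeta_{t+1}\|^4\leq C(\cE_t^2+|v_{t+1}|^4)$ and $\tau\leq r_1+\kappa$. For small $r_1$ and $\kappa$, Young's inequality gives
\[
E\cE_{t+L}^2\leq(1-\lambda_1\gamma)E\cE_t^2+C\gamma|v_{t+1}|^4+\epsilon_T .
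\]
Iterate from time $j$, and use \eqref{eq:slow} for a last incomplete block. This proves the first claim. The others follow by taking $j=m$ and then $j=T-m$, since $v_{T-m+1}=0$ and $\gamma m\geq r^8T$.
\end{proof}

We can now compare $G_T(0)$ with the value of $G_T$ at the true effect. On $\Omega$, the point $u_0=\alpha-a$ satisfies $|u_0|\leq C_0r^2\leq r/2$. Define
\[
Q(\theta)=\one_\Omega\sum_{t=m+1}^T\zeta_t(u_0)^\top s_t(\theta,\alpha),
\]
so that $G_T(u_0)=G_m(u_0)+Q(\theta)$ on $\Omega$. On that event, \eqref{eq:eval} gives $|G_T(0)-G_T(u_0)|\leq r\gamma^{-1}\|h_T\|$. On $\Omega^c$ we use $|G_T(0)|\leq1+\sum_tM_t\|\zeta_t\|$. By Lemma~\ref{le:stab} and \eqref{eq:bad},
\begin{equation}\label{eq:mart}
\big\|G_T(0)-\one_\Omega G_m(u_0)-Q(\theta)\big\|_{L_4}\leq\epsilon_T\qquad\text{for }|\theta-\theta_0|\leq\kappa r .
\end{equation}
Since $\Omega$ and $u_0$ are $\cF_m$-measurable, $Q(\theta_0)$ is a sum of martingale differences.

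\subsection{Proofs of Theorem~\ref{thm:bias} and Corollary~\ref{cor:set}}\label{sec:pbias}

Let $U=\{\theta\in\bbR^p:|\theta-\theta_0|\leq r^{3/2}\}$. Suppose that a random holomorphic function $g$ has $\|g(\theta)\|_{L_4}\leq b$ for all complex $|\theta-\theta_0|\leq\kappa r$. Cauchy's formula on the polydisc of radius $\kappa r/\sqrt p$ and Minkowski's inequality give
\begin{equation}\label{eq:cauchy}
\big\|\sup_U|\dot g|\big\|_{L_4}\leq Cb/r,\qquad \big\|\sup_U|\ddot g|\big\|_{L_4}\leq Cb/r^2 .
\end{equation}
Put $J=-T^{-1}E\dot\phi(\theta_0)$ and $\Sigma=T^{-1}E\phi(\theta_0)\phi(\theta_0)^\top$. We write $\sum'$ for a sum over $m<t\leq T-m$.

\begin{Lemma}\label{le:mom}
The following statements hold.
\begin{enumerate}
\item[(a)] $|E\phi(\theta_0)|\leq\epsilon_T$ and $\|\phi(\theta_0)\|_{L_4}\leq C\sqrt T$.
\item[(b)] $\|\sup_U|\dot\phi|\|_{L_4}\leq CT$ and $\|\sup_U|\ddot\phi|\|_{L_4}\leq CT/r$.
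\item[(c)] For unit vectors $v,w$, with $\zeta_t$ computed from $v$ at $\theta=\theta_0$,
\begin{align*}
v^\top Jw&=T^{-1}{\sum}'E\big[\zeta_t(0)^\top I_t\,(w,0)\big]+O(r),\\
v^\top\Sigma v&=T^{-1}{\sum}'E\big[\zeta_t(0)^\top I_t\,\zeta_t(0)\big]+O(r).
\end{align*}
\item[(d)] $v^\top Jv\geq c$ and $v^\top\Sigma v\geq c$ for all unit vectors $v$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We have $EQ(\theta_0)=0$. Burkholder's inequality and Lemma~\ref{le:stab} give $\|Q(\theta_0)\|_{L_4}\leq C\sqrt T$. Now use \eqref{eq:mart}.

(b) We have $v^\top\phi(\theta)=\sum_t\zeta_t(0)^\top s_t(\theta,a)$. For $|\theta-\theta_0|\leq\kappa r$, the conditional mean $E[s_t(\theta,a)\mid\cG_t]$ is $O(r)$ on $\Omega$ and bounded on $\Omega^c$. Separate the martingale part from the conditional means. With \eqref{eq:bad}, this gives $\|\phi(\theta)\|_{L_4}\leq C(\sqrt T+rT)\leq CrT$. Apply \eqref{eq:cauchy}.

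(c) By \eqref{eq:mart} and \eqref{eq:cauchy}, we may replace $v^\top\phi$ by $Q$ in both quantities, with error $\epsilon_T$. Differentiate $Q$ at $\theta_0$ in the direction $w$. The terms in which the derivative falls on $\zeta_t$ have mean zero, because $\one_\Omega\dot\zeta_t(u_0)$ is $\cF_{t-1}$-measurable and lies in $L_4$ by \eqref{eq:cauchy}. Hence
\begin{align*}
Tv^\top Jw&=\sum_{t>m}E\big[\one_\Omega\,\zeta_t(u_0)^\top I(X_t,\beta_0)\,(w,0)\big]+O(\epsilon_T),\\
Tv^\top\Sigma v&=\sum_{t>m}E\big[\one_\Omega\,\zeta_t(u_0)^\top I(X_t,\beta_0)\,\zeta_t(u_0)\big]+O(\epsilon_T).
\end{align*}
On $\Omega$ we have $|\zeta_t(u_0)-\zeta_t(0)|\leq Cr\|\zeta_t\|$ by \eqref{eq:eval}, and $|I(X_t,\beta_0)-I_t|\leq Cr^2$. After these substitutions, the indicator can be dropped by \eqref{eq:bad}. The last $m$ periods contribute $O(rT)$.

(d) At $\theta=\theta_0$ all Taylor coefficients are real, and $\tau=r$. Sum Lemma~\ref{le:energy} over $m<t\leq T-m$. Since $\cE_m=0\leq\cE_{T-m}$,
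\begin{equation}\label{eq:passive}
{\sum}'E\langle(0,h_{t-1}),I_t\zeta_t\rangle\leq CrT .
\end{equation}
By \eqref{eq:exc} and \eqref{eq:slow}, each complete block $t+1,\ldots,t+L$ in this range satisfies
\[
\sum_{j=t+1}^{t+L}E\langle\zeta_j,I_j\zeta_j\rangle\geq(\lambda_1-Cr^6)E\|\zeta_{t+1}\|^2\geq\lambda_1/2 .
\]
Thus $\sum'E\langle\zeta_t,I_t\zeta_t\rangle\geq cT$. As $(v,0)$ is a constant function,
\[
\zeta_t(0)^\top I_t\,(v,0)=\langle(v,0),I_t\zeta_t\rangle=\langle\zeta_t,I_t\zeta_t\rangle-\langle(0,h_{t-1}),I_t\zeta_t\rangle .
\]
For $w=v$ and small $r$, the first average in (c) is therefore at least $c-Cr\geq c/2$. By Cauchy--Schwarz, its square is at most a constant times the second average in (c). Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bias}]
The bias bound is Lemma~\ref{le:mom}(a). By part (b), $|E\dot\phi(\theta)-E\dot\phi(\theta_0)|\leq CTr^{1/2}$ on $U$. Together with part (d), this gives the second claim for small $r$.
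\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:set}]
Take $r=r_1$. Since $\Theta$ is bounded, we may assume that $T$ is large. Let $\theta\in\Theta_T$, and choose a structure with parameter $\theta$ and the true observed law. It satisfies Assumption~\ref{as:2}, so Lemma~\ref{le:pilot} and Theorem~\ref{thm:bias} apply to both structures. The statistic $\widetilde\theta$ has the same law under both. It is within $C_0r^2$ of each of $\theta$ and $\theta_0$ with probability above $1/2$. Hence $|\theta-\theta_0|\leq2C_0r^2\leq r^{3/2}$. The function $E\phi(\cdot)$ is also the same under both structures, and therefore
\[
cT|\theta-\theta_0|^2\leq(\theta-\theta_0)^\top\{E\phi(\theta_0)-E\phi(\theta)\}\leq2\epsilon_T|\theta-\theta_0| .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clt}}

Choose $C_1$ in \eqref{eq:tune} so large that $\epsilon_T\leq(nT)^{-2}$, and $r_1$ so small that $U\subset\Theta$. Let $\bar J$ and $\bar\Sigma$ be the averages of $J$ and $\Sigma$ over the units. By Lemma~\ref{le:mom}, they are bounded and satisfy $v^\top\bar Jv\geq c$ and $v^\top\bar\Sigma v\geq c$ for unit vectors $v$.

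The variables $\phi_i(\theta_0)/\sqrt T$ are independent, with bounded fourth moments and means of size at most $\epsilon_T$. Lyapunov's theorem gives
\begin{equation}\label{eq:lyap}
\sqrt{nT}\,\bar\Sigma^{-1/2}\Phi_n(\theta_0)\rightsquigarrow N_p(0,\mathrm{Id}).
\end{equation}
By Lemma~\ref{le:mom}(b) and Chebyshev's inequality, uniformly in $\theta\in U$,
\begin{equation}\label{eq:jac}
|\dot\Phi_n(\theta)+\bar J|\leq O_P(n^{-1/2})+\{C+o_P(1)\}|\theta-\theta_0|/r .
\end{equation}
Since $|\theta-\theta_0|/r\leq r^{1/2}$ on $U$, with probability tending to one
\[
(\theta-\theta')^\top\{\Phi_n(\theta')-\Phi_n(\theta)\}\geq(c/2)|\theta-\theta'|^2\qquad\text{for all }\theta,\theta'\in U .
\]
Moreover, $\Phi_n(\theta_0)=O_P((nT)^{-1/2})=o_P(r^4)$. Thus $(\theta-\theta_0)^\top\Phi_n(\theta)<0$ on the boundary of $U$. By Brouwer's theorem and the last display, $\Phi_n$ has exactly one zero in $U$, at distance $O_P((nT)^{-1/2})$ from $\theta_0$.

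By Lemma~\ref{le:pilot}, all $n$ events $\Omega$ occur with probability tending to one, and then $|\bar\theta-\theta_0|\leq C_0r^2$. For small $r_1$, the zero in $U$ is therefore nearer to $\bar\theta$ than any point outside $U$. So it equals $\widehat\theta$.

Now $|\widehat\theta-\theta_0|/r=o_P(1)$, and \eqref{eq:jac} gives $\widehat J=\bar J+o_P(1)$ and $\Phi_n(\theta_0)=\{\bar J+o_P(1)\}(\widehat\theta-\theta_0)$. Finally, Lemma~\ref{le:mom}(b) gives
\[
\frac1{nT}\sum_{i=1}^n|\phi_i(\widehat\theta)-\phi_i(\theta_0)|^2=O_P(T)\,|\widehat\theta-\theta_0|^2=O_P(1/n).
\]
With the fourth moment bound, this implies $\widehat\Sigma=\bar\Sigma+o_P(1)$. The theorem follows from \eqref{eq:lyap}. \qed

\subsection{Proof of Theorem~\ref{thm:eff}}

By the previous proof, it suffices to show that $J\to\widetilde I$ and $\Sigma\to\widetilde I$.

Apply the martingale law of large numbers to the blocks in \eqref{eq:exc}. For each fixed $\beta$, the smallest eigenvalue of $N^{-1}\sum_{j\leq N}I(X_j,\beta)$ then has lower limit at least $\lambda_1/L$ almost surely. By the Lipschitz property, this holds for all $\beta$ simultaneously. Hence $\bar I\succeq\lambda_1/L$, and $h^\ast$ is bounded.

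Fix a unit vector $v$, take $\theta=\theta_0$, and put $\zeta^\ast=(v,h^\ast v)$. We have
\[
\gamma^{-1}h_{T-m}(0)={\sum}'D\Delta_t(0).
\]
The left side has $L_2$-norm at most $C/\gamma$. By \eqref{eq:hardy}, each summand has $L_2$-norm at most $C/r$. By \eqref{eq:drift}, its conditional mean on $\Omega$ is $-\{I_t\zeta_t(0)\}^\alpha+O(r\|\zeta_t\|)$, where the superscript selects the last $k$ coordinates. Separating the martingale part and using \eqref{eq:bad}, we get
\[
\Big\|{\sum}'\{I_t\zeta_t(0)\}^\alpha\Big\|_{L_2}\leq C(\gamma^{-1}+\sqrt T/r+rT)\leq CrT .
\]
Since $h^\ast$ is bounded, $|\sum'E\langle(0,h^\ast v),I_t\zeta_t\rangle|\leq CrT$. Combined with \eqref{eq:passive}, this gives
\begin{equation}\label{eq:track}
T^{-1}{\sum}'E\langle\zeta_t-\zeta^\ast,I_t\zeta_t\rangle\leq Cr .
\end{equation}

We may replace $I_t$ by $\bar I$ in \eqref{eq:track}, with error $o(1)$. First replace it by $I(X_t,\beta_0)$, at a cost $O(r^2+\epsilon_T)$. Next split the sum into blocks of a fixed length $N$, and freeze $\zeta_t$ at the start of each block. By \eqref{eq:step} and Lemma~\ref{le:stab}, this costs $O(Nr^6+N/T)$. Since $\|\zeta_t\|$ is bounded in $L_4$, the remaining error is at most
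\[
C\sup_t\Big\|\frac1N\sum_{j=t+1}^{t+N}I(X_j,\beta_0)-\bar I\Big\|_{L_2}.
\]
This tends to zero as $N\to\infty$, by Assumption~\ref{as:3} and the boundedness of $I$.

The first $p$ coordinates of $\zeta_t-\zeta^\ast$ vanish, and so do the last $k$ coordinates of $\bar I\zeta^\ast$. Hence
\[
\langle\zeta_t-\zeta^\ast,\bar I\zeta_t\rangle=\langle\zeta_t-\zeta^\ast,\bar I(\zeta_t-\zeta^\ast)\rangle\geq c\|\zeta_t-\zeta^\ast\|^2 .
\]
We conclude that $T^{-1}\sum'E\|\zeta_t-\zeta^\ast\|^2\to0$. Lemma~\ref{le:mom}(c), Assumption~\ref{as:3} and $m/T\to0$ now give
\[
v^\top Jw\to E[\zeta^{\ast\top}\bar I\,(w,0)]=v^\top\widetilde Iw,\qquad
v^\top\Sigma v\to E[\zeta^{\ast\top}\bar I\zeta^\ast]=v^\top\widetilde Iv,
\]
as required. \qed

\subsection{Proof of Corollary~\ref{cor:ape}}

Here $v=0$ and $\|h_m\|\leq C\gamma$. Lemma~\ref{le:stab} gives
\[
(E\|h_t\|^4)^{1/4}\leq C\gamma e^{-c\gamma(t-m)}+\epsilon_T .
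\]
Thus $Q(\theta_0)$ has mean zero and variance at most $C\gamma$. By \eqref{eq:mart} and Lemma~\ref{le:pilot},
\[
\|\chi(\theta_0)-\psi(\theta_0,\alpha)-Q(\theta_0)\|_{L_4}\leq\epsilon_T .
\]
Averaging over the independent units proves the claim with $\theta_0$ in place of $\widehat\theta$.

Next, $\chi(\theta)-\psi(\theta,a)=\sum_th_{t-1}(0)^\top s_t^\alpha(\theta,a)$. As in the proof of Lemma~\ref{le:mom}(b), its $L_4$-norm is at most $C(\sqrt\gamma+r)\leq Cr$ for $|\theta-\theta_0|\leq\kappa r$. Hence $\|\sup_U|\dot\chi|\|_{L_4}\leq C$ by \eqref{eq:cauchy}. Substituting $\widehat\theta$ therefore adds an error $O_P((nT)^{-1/2})$, and $1/T\leq\gamma$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

Take $\cB=\Theta\times[-A',A']$. The functions $\log F$ and $\log(1-F)$ extend holomorphically to a neighborhood of any compact interval. So Assumption~\ref{as:1} holds with a constant $M$. For $\Delta=\beta-\beta'$ and $z=(x^\top,1)^\top$, we have $d_x(\beta,\beta')\geq c|\Delta^\top z|\geq c'|\Delta^\top z|^2/|\Delta|$. Thus (B1) implies Assumption~\ref{as:2}.

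If $|\alpha|\leq A$, all conditional means of $Y_t$ lie in $[2q,1-2q]$. If $|\alpha|>A'$, they are either all at most $q/2$ or all at least $1-q/2$. By Azuma's inequality,
\[
P(\Lambda)\geq\pi_0-2e^{-cm}\geq\pi_0/2,\qquad P(\Lambda\cap\{|\alpha|>A'\})\leq2e^{-cm}.
\]
The first bound concerns the observed law only, and the second does not use (B2). Both therefore hold for every competing structure as well.

Redefine $\Omega=\{|\alpha|\leq A',\ |\widetilde\beta-\beta_0|\leq C_0r^2\}$. The proof of Lemma~\ref{le:pilot} bounds $P(\{|\alpha|\leq A'\}\setminus\Omega)$. Hence $P(\Omega^c\mid\Lambda)\leq\exp(-cr^5T)$.

The arguments of Sections~\ref{sec:stab} and~\ref{sec:pbias} use only four properties of the structure:
\begin{itemize}
\item the bound on $P(\Omega^c)$;
\item the model \eqref{eq:model} for $t>m$, with $\beta_0\in\cB$ on $\Omega$;
\item inequality \eqref{eq:exc} for $t\geq m$;
\item the bound $E[M_t^4\mid\cG_t]\leq K$.
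\end{itemize}
Since $\Lambda\in\cO_m$ and $M$ is constant, all four hold under $P(\cdot\mid\Lambda)$. So Lemma~\ref{le:mom} and Theorem~\ref{thm:bias} hold under this conditional law, and the proof of Corollary~\ref{cor:set} applies.

Given the set of retained units, these units are independent with laws $P(\cdot\mid\Lambda)$. Their number lies between $n\pi_0/4$ and $n$ with probability tending to one. The proof of Theorem~\ref{thm:clt} therefore applies to them conditionally. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

We describe a structure through the successive conditional laws of $\alpha$ given the observations. Feedback can produce any family of such laws that averages back to the previous one; this is the splitting device of \citet{AM95}. We shift these laws by a $\theta$-dependent amount that keeps every observable transition probability fixed.

\medskip\noindent\underline{Conditional laws of the effect.}
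Let $o$ be an observed history of length $t-1$, and let $\rho_o$ be the true conditional density of $\alpha$ given $o$, with respect to $\pi$. Starting from $\rho_\emptyset=1$, Bayes' rule gives
\begin{align*}
\bar g_o(x)&=\int g_t(x\mid o,\cdot)\,\rho_o\,d\pi, & \rho_{o,x}&=\rho_o\,g_t(x\mid o,\cdot)/\bar g_o(x),\\
\bar f_{o,x}(y)&=\int f(y\mid x,\theta_0,\cdot)\,\rho_{o,x}\,d\pi, & \rho_{o,x,y}&=\rho_{o,x}\,f(y\mid x,\theta_0,\cdot)/\bar f_{o,x}(y).
\end{align*}
The density of the observed path is the product of the factors $\bar g_o(x)\bar f_{o,x}(y)$ along the path. The functions $g_t$ and $f$ are bounded above and away from zero. Hence all the densities $\rho$ take values in $[C_2^{-T},C_2^T]$ for some constant $C_2$.

Fix $\theta$ near $\theta_0$ and write $F_x=F(\theta^\top x+\cdot)$. Starting from $\rho'_\emptyset=1$, we shall construct functions $\rho'_{o,x}$ such that
\begin{equation}\label{eq:split}
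\int\rho'_{o,x}\,d\pi=1,\qquad \int\rho'_{o,x}\,\bar g_o(x)\,d\nu(x)=\rho'_o,\qquad \int F_x\,\rho'_{o,x}\,d\pi=\bar f_{o,x}(1).
\end{equation}
We then put $\rho'_{o,x,y}=\rho'_{o,x}f(y\mid x,\theta,\cdot)/\bar f_{o,x}(y)$, which has $\pi$-integral one by \eqref{eq:split}.

Suppose that all these functions are positive. Then
\[
g'_t(x\mid o,\alpha)=\bar g_o(x)\,\rho'_{o,x}(\alpha)/\rho'_o(\alpha)
\]
is a probability density in $x$. Consider the structure with parameter $\theta$, effect law $\pi$ and feedback $g_t'$. Its joint density telescopes to the last $\rho'$ times the product of the factors $\bar g_o(x)\bar f_{o,x}(y)$. Integrating out $\alpha$ gives the true observed law, so $\theta\in\Theta_T$.

\medskip\noindent\underline{An invertible operator.}
Let $(\cdot,\cdot)_\pi$ be the inner product of $L_2(\pi)$. Let $\sigma_x$ be the standard deviation of $F_x$ under $\pi$, and put $e_x=(F_x-\int F_x\,d\pi)/\sigma_x$. By strict monotonicity and compactness, $\sigma_x\geq c$ and $\|e_x\|_\infty\leq C$, where suprema are over the support of $\pi$.

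The operator $w\mapsto\int(w,e_x)_\pi\,e_x\,d\nu(x)$ is positive and has trace one. We claim that its norm at $\theta=\theta_0$ is below one; this corresponds to the linear independence condition of \citet{BDG23}. Otherwise there is a function $e$ with $e_x=\pm e$ for $\nu$-almost all $x$. Since $\theta_0^\top x$ is not $\nu$-almost surely constant, there would be numbers $\ell\neq0$, $c_0$ and $c_1$ such that
\[
F(z+\ell)=c_0+c_1F(z)
\]
for all $z$ in a bounded infinite set. By analyticity, this would hold on $\bbR$. Letting $z\to-\infty$ and $z\to\infty$ gives $c_0=0$ and $c_1=1$, which contradicts $F'>0$.

By continuity, the norm is at most $1-c$ for $\theta$ near $\theta_0$. Define $\mathsf K_ow=\int(w,e_x)_\pi\,e_x\,\bar g_o(x)\,d\nu(x)$. Since $\bar g_o\geq\underline g$,
\[
(w,w-\mathsf K_ow)_\pi=\int\{(w,w)_\pi-(w,e_x)_\pi^2\}\,\bar g_o(x)\,d\nu(x)\geq c\,\underline g\,(w,w)_\pi .
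\]
Hence $\mathrm{Id}-\mathsf K_o$ has an inverse that is bounded uniformly in $o$ and preserves mean zero. The inverse is given by a Neumann series, so it is measurable in $o$. It is also uniformly bounded in the supremum norm, because it equals $\mathrm{Id}+\mathsf K_o(\mathrm{Id}-\mathsf K_o)^{-1}$ and $\mathsf K_o$ maps $L_2(\pi)$ boundedly into the bounded functions.

\medskip\noindent\underline{Construction of the shift.}
Suppose that $\rho_o'$ has been constructed, so that $\rho_o'-\rho_o$ has $\pi$-mean zero. Define
\begin{align*}
b_x&=\sigma_x^{-1}\int\{F(\theta_0^\top x+\cdot)-F_x\}\,\rho_{o,x}\,d\pi,\\
w&=(\mathrm{Id}-\mathsf K_o)^{-1}\Big(\rho_o'-\rho_o-\int b_xe_x\,\bar g_o(x)\,d\nu(x)\Big),\\
\rho'_{o,x}&=\rho_{o,x}+w+\{b_x-(w,e_x)_\pi\}\,e_x .
\end{align*}
The difference $\rho'_{o,x}-\rho_{o,x}$ has $\pi$-mean zero. Its average under $\bar g_o\,d\nu$ is $\rho'_o-\rho_o$, and its inner product with $e_x$ is $b_x$. These three facts are the three equations in \eqref{eq:split}.

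Since $|b_x|\leq C|\theta-\theta_0|$, we have
\begin{align*}
\|\rho'_{o,x}-\rho_{o,x}\|_\infty&\leq C\big(\|\rho'_o-\rho_o\|_\infty+|\theta-\theta_0|\big),\\
\|\rho'_{o,x,y}-\rho_{o,x,y}\|_\infty&\leq C\big(\|\rho'_{o,x}-\rho_{o,x}\|_\infty+C_2^T|\theta-\theta_0|\big).
\end{align*}
By induction over the $T$ periods, all these differences are at most $C_3^T|\theta-\theta_0|$ for some constant $C_3$. Now let $|\theta-\theta_0|\leq e^{-CT}$ with $C$ large. Then $\theta$ lies in $\Theta$ and in the neighborhood used above, and all the differences are below $C_2^{-T}/2$. So every $\rho'$ is positive, which completes the proof. \qed

\end{document}
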